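\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\pr}{\operatorname{pr}}
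\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ph}{\varphi}

\title{Factorization of $\ell$-adic representations of positive expected dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a finite field. Let $\rho$ be an $\ell$-adic representation of its fundamental group whose geometric image is Zariski dense in an almost simple group $G$. Suppose that $\dim H^1(\Ad\rho)>\dim H^2(\Ad\rho)$ in geometric \'etale cohomology, as happens when $\rho$ is unobstructed and not rigid. We prove that, after a generically finite cover, $\Ad\rho$ comes from a variety of dimension less than $5\dim G$. This is an analogue of Zuo's factorization theorem in characteristic $p$, valid for every $G$ and every $p$. The proof constructs the fibration from a Frobenius-stable $p$-adic foliation at the generic point of $X$.
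\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Since the work of B.~Mazur \cite{Ma}, the deformations of a continuous representation $\rho$ have been measured by the numbers $h^i=\dim H^i(\Ad\rho)$. The deformation ring has $h^1$ generators and at most $h^2$ relations, so its expected dimension is $h^1-h^2$. For the \'etale fundamental group of a smooth proper variety $X$, J.~Ant\'onio \cite{An} assembled these local theories into a derived analytic moduli stack, whose tangent complex is the shifted \'etale cohomology of the adjoint representation. In characteristic $p$, Frobenius acts on the moduli, and P.~Deligne \cite{De3} proposed to study arithmetic local systems as its fixed points. Once the space exists, one wants to know where its positive-dimensional parts come from.

Over $\mathbb C$ they come from varieties of small dimension. C.~Simpson proved that a non-rigid Zariski dense representation into $\mathrm{SL}_2$ comes from an orbifold curve \cite{Si,CS}. K.~Zuo proved that for an almost simple group $G$ such a representation comes, after a cover, from a variety of dimension at most the rank of $G$ \cite{Zu}. The proofs use harmonic metrics, and they do not apply to a variety in characteristic $p$ which does not lift. The closest work in characteristic $p$ is that of R.~Krishnamoorthy and A.~P\'al \cite{KP}, which relates local systems of rank two to abelian schemes.

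We prove a factorization theorem in characteristic $p$ for arbitrary $G$. Let $X_0$ be a smooth, projective, geometrically connected variety over $\bF_q$, and put $X=X_0\otimes\overline\bF_p$. Let $\ell\ne p$, let $G$ be a connected almost simple group over $\overline\bQ_\ell$, and let
\[
\rho\colon \pi_1(X_0)\to G(\overline\bQ_\ell)
\]
be a continuous homomorphism such that $\rho(\pi_1(X))$ is Zariski dense. We write $\Ad\rho$ for the lisse sheaf with fibre $\operatorname{Lie}G$. We say that $\rho$ \emph{factors through dimension $a$} if there are morphisms of smooth connected $\overline\bF_p$-varieties
\[
X\longleftarrow X'\longrightarrow B,\qquad \dim B=a,
\]
the first dominant and generically finite, the second smooth and projective with connected fibres, such that $\Ad\rho|_{X'}$ is the pullback of a lisse sheaf on $B$.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:A}
At least one of the following holds.
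\begin{enumerate}
\item The representation $\rho$ factors through some dimension $a<5\dim G$.
\item For every $\alpha$, the multiplicity of $\alpha$ as an eigenvalue of Frobenius on $H^1(X,\Ad\rho)$ is at most the multiplicity of $\alpha^2$ on $H^2(X,\Ad\rho)$.
\end{enumerate}
Moreover, (1) holds whenever $\dim H^1(X,\Ad\rho)>\dim H^2(X,\Ad\rho)$. In particular it holds if $H^2(X,\Ad\rho)=0$ and $\rho$ is not rigid.
\end{theorem}

This is a non-abelian inequality of Castelnuovo--de Franchis type: in the absence of a fibration, $h^2\ge h^1$. We deduce it from a statement about a crystalline companion $\cA$ of $\Ad\rho$.

\begin{theorem}[Theorem \ref{thm:crys}]\label{intro:B}
Suppose that $\cA$ is not unit-root. Let $u\in H^1(X_0,\cA)$ be a nonzero eigenvector of Frobenius, of slope $\lambda>0$, with $[u,u]=0$. Then $\rho$ factors through some dimension $a<(1+2/\lambda)\dim G$.
\end{theorem}

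These results fall short of Zuo's theorem in two ways. The bound is $5\dim G$ instead of the rank, so Theorem \ref{intro:A} has content only when $\dim X\ge5\dim G$. We also need more than non-rigidity of $\rho$. An $\ell$-adic deformation gives a class with $[u,u]=0$ in $\ell$-adic cohomology, but we do not know how to transfer this equation to $\cA$. The numerical hypothesis does transfer.

The main difficulty is to produce a fibration from cohomological information. The class $u$ extends to a formal deformation of $\cA$, on whose parameter $t$ Frobenius acts with slope $\lambda$. At the generic point of $X$, this deformation is a flat connection with values in an open subalgebra $\fn$ of $\fg[[t]]$. The algebra $\fn$ is infinite-dimensional, but only boundedly many of its slopes are small. We prove in Theorem \ref{thm:local} that such a connection is trivial along an algebraic fibration of bounded codimension.

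In \S2 we study foliations preserved by a lift of Frobenius. We show that a component of the connection either can be removed along the leaves, or defines a smaller foliation which is preserved by a new lift of Frobenius. An inequality for the different of Frobenius limits the number of times the second case occurs. In \S3 we iterate this alternative, and we show that the resulting leaves lie in the fibres of an algebraic fibration along which the connection is trivial. In \S4 we return to $X$. There we use the existence of crystalline companions, due to T.~Abe and K.~Kedlaya, and the parabolicity theorem of M.~D'Addezio, as refined by D'Addezio and P.~van Hoften.

Some of the ideas have older sources. Adapting a lift of Frobenius to a differential form goes back to Lubin--Tate theory and to B.~Dwork's excellent lifts \cite{Dw}. The algebraicity argument is modelled on P.~Molino's structure theory of foliations \cite{Mo} and on the differential proof of Ax--Schanuel theorems \cite{BCFN}. The use of weights to remove higher obstructions is due to Deligne; see \cite{De1,Pr}.

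\subsection{Notations and Conventions}
\begin{enumerate}
\item In \S2 and \S3, $\Lambda$ is a finite extension of $\bQ_p$ with residue field $\bF_q$ and uniformizer $\pi$. The valuation $v$ is normalized by $v(q)=1$, and the \emph{slope} of $\beta$ is $v(\beta)$.
\item For a perfect field $k\supset\bF_q$ we put $\Lambda_k=W(k)\otimes_{W(\bF_q)}\Lambda$.
\item The letter $C$ denotes a complete algebraically closed extension of $\Lambda$, which we enlarge freely. Analytic spaces over $C$ are Berkovich spaces.
\item Derivations and differentials of $p$-adic fields are continuous and $\Lambda$-linear. Tensor products with pro-finite-dimensional vector spaces are completed.
\item We often use the Ax--Sen--Tate theorem \cite{Ax}: if $E$ is a complete non-archimedean field of characteristic zero, the Galois invariants in the completion of $\overline E$ are the elements of $E$.
\end{enumerate}

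\section{Frobenius-stable foliations}

In this section we define a class of foliations on $p$-adic fields, together with two operations on them. These are given by Propositions \ref{prop:dense} and \ref{prop:cut}.

\subsection{Preliminaries}

\begin{definition}
A \emph{Cohen field} of rank $n$ is a complete discretely valued extension $E$ of $\Lambda$ with uniformizer $\pi$, whose residue field $K$ is separably closed and satisfies $[K:K^p]=p^n$. Its \emph{core} is the algebraically closed field $k=\bigcap_m K^{p^m}$. A \emph{Frobenius lift} is a continuous $\Lambda$-endomorphism $\ph$ of $E$ inducing the $q$-th power map on $K$.
\end{definition}

The field $E$ contains $\Lambda_k$ canonically, and $[E:\ph E]=q^n$. If $s_1,\dots,s_n\in\cO_E$ lift a $p$-basis of $K$, then $\cO_E$ is $\pi$-adically formally \'etale over $\cO_\Lambda[s_1,\dots,s_n]$. Hence the $ds_i$ form a basis of $\Omega_E$. For the same reason, an embedding of residue fields lifts to Cohen fields, uniquely once the images of the $s_i$ are chosen.

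\begin{definition}
A \emph{point} of $E$ is an isometric $\Lambda$-embedding $\xi\colon E\to C$. We write $a(\xi)$ for $\xi(a)$, and $\ph\xi$ for $\xi\circ\ph$. Two points $\xi,\eta$ are \emph{near} if
\[
|\eta-\xi|:=\sup_{a\in\cO_E}|a(\eta)-a(\xi)|<1 .
\]
\end{definition}

By Taylor expansion, the points near $\xi$ form an open unit polydisc $D_\xi$ with coordinates $s_i-s_i(\xi)$. Each $a\in E$ is an analytic function on $D_\xi$ of constant absolute value $|a|$. A finite extension of $E$ therefore defines a finite \'etale cover of $D_\xi$. For a finite extension of Cohen fields the residue extension is purely inseparable, and this cover is the restriction map between the two polydiscs. In particular $\ph\colon D_\xi\to D_{\ph\xi}$ is finite \'etale of degree $q^n$. It contracts:
\begin{equation}\label{eq:contract}
|\ph\eta-\ph\xi|\le\max\big(|\pi|\,|\eta-\xi|,\ |\eta-\xi|^q\big).
\end{equation}

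\begin{remark}\label{rem:homog}
Every point is obtained from the inclusion of $E$ in its completed algebraic closure by extending $C$. So a property of points which is insensitive to extension of $C$ holds for all points as soon as it holds for one. We call this \emph{homogeneity}. By Ax--Sen--Tate, a $C$-valued function of points which commutes with all isometric $\Lambda$-embeddings $C\to C'$ is an element of $E$.
\end{remark}

\begin{lemma}\label{lem:quot}
Let $S$ be an equivalence relation on the points of $E$, whose classes $S_\xi$ are finite subsets of $D_\xi$ and commute with extension of $C$. Let $E^S\subset E$ consist of the elements constant on each class. Then $E^S$ is a Cohen field of rank $n$ and of finite index in $E$. The classes of $S$ are the fibres of restriction to $E^S$.
\end{lemma}

\begin{proof}
For $a\in E$, the coefficients of $\prod_{\eta\in S_\xi}(Z-a(\eta))$ are elements of $E$ by Remark \ref{rem:homog}, and they lie in $E^S$. Hence $[E:E^S]\le\#S_\xi$. The members of $S_\xi$ are distinct embeddings over $E^S$, so equality holds and there are no others. The subfield $E^S$ is closed and contains $\Lambda$. The conjugates of an element of $\cO_E$ are congruent to one another, so the residue extension is finite and purely inseparable.
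\end{proof}

\begin{definition}
The \emph{excess} of a finite extension $E_2/E_1$ of Cohen fields, with different $\mathfrak d$, is
\[
e(E_2/E_1)=v([E_2:E_1])-v(\mathfrak d).
\]
\end{definition}

The excess is additive in towers. Since the ramification index is $1$, the ideal $\operatorname{Tr}(\cO_{E_2})$ has the same valuation as $\mathfrak d$. This ideal contains the degree, so $e\ge0$.

Let $\mu$ be a nonzero $n$-form on $E$, and write $\ph^*\mu=J\mu$. The valuation of $J$ does not depend on $\mu$. Since $\cO_E$ is a finite flat complete intersection over $\ph\cO_E$, its different is its Jacobian ideal. Therefore
\begin{equation}\label{eq:jac}
e(E/\ph E)=n-v(J).
\end{equation}

\begin{notation}\label{not:perfect}
Put $\widetilde E=\Lambda_{\overline K}$, with its Frobenius automorphism. A Frobenius lift $\ph$ determines a unique equivariant embedding $E\to\widetilde E$ lifting $K\subset\overline K$. By \eqref{eq:contract}, it is the limit of $\ph^{-m}\circ\iota\circ\ph^m$, where $\iota$ is any embedding lifting $K\subset\overline K$. The union of the fields $\ph^{-m}E$ is dense in $\widetilde E$.

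A \emph{perfect point} is a point $x$ of $\widetilde E$. It is the same as the sequence of points $x_m=x\circ\ph^{-m}|_E$ of $E$, which satisfy $\ph x_{m+1}=x_m$. The field $\widetilde E$ depends only on $\overline K$, whereas the $x_m$ depend on $E$ and on $\ph$.
\end{notation}

\subsection{Frames and their leaves}

\begin{definition}
A \emph{frame} of dimension $r$ is a Cohen field $E$ with a Frobenius lift $\ph$ and commuting, $E$-linearly independent derivations $\partial_1,\dots,\partial_r$ such that
\[
\partial_j\circ\ph=q\,\ph\circ\partial_j .
\]
Its \emph{foliation} $\cF$ is the $E$-span of the $\partial_j$. Its \emph{excess} is $e(E/\ph E)$.
\end{definition}

Equivalently, $\cF$ is an integrable foliation preserved by $\ph$, with a basis of $\cF^\vee$ consisting of closed forms on which $\ph^*$ acts by $q$. A \emph{standard frame} is given by $\ph(s_j)=s_j^q$ and $\partial_j=s_j\,\partial/\partial s_j$. It has dimension $n$ and excess $0$.

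\begin{construction}
Fix a small radius $\varepsilon\in|\Lambda^\times|$. The map $z\mapsto\xi\circ\exp(\sum z_j\partial_j)$ embeds the polydisc $|z|\le\varepsilon$ in $D_\xi$. Call its image $Y_{\xi,0}$. The map $\ph$ sends $Y_{\xi,0}$ into $Y_{\ph\xi,0}$ by $z\mapsto qz$.

Let $Y_{\xi,m}$ be the connected component of $\ph^{-m}(Y_{\ph^m\xi,0})$ containing $\xi$. The $Y_{\xi,m}$ form an increasing sequence of smooth connected affinoids tangent to $\cF$. Their union $Y_\xi$ is the \emph{leaf} through $\xi$. If $\eta\in Y_{\xi,m}$, then $Y_{\eta,m}=Y_{\xi,m}$. The coordinates $z_j$ extend to $Y_{\xi,m}$ as $q^{-m}z_j\circ\ph^m$, and they make $Y_{\xi,m}$ a finite \'etale cover of a polydisc.
\end{construction}

\begin{lemma}\label{lem:leaves}
\begin{enumerate}
\item A morphism from a smooth connected affinoid to $D_\xi$ which is tangent to $\cF$ and passes through $\xi$ factors through some $Y_{\xi,m}$.
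\item The reduction of $Y_{\xi,m}$ is smooth and irreducible.
\item The map $\ph\colon Y_\xi\to Y_{\ph\xi}$ is finite \'etale and surjective, of degree $d\le q^n$ independent of $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On a small polydisc around a point $\zeta$, the foliation has $n-r$ analytic first integrals whose common zero set contains $\zeta$ and lies in $Y_{\zeta,0}$. By homogeneity, the radius of this polydisc can be chosen independently of $\zeta$. By \eqref{eq:contract}, some $\ph^m$ maps our affinoid into such a polydisc around $\ph^m\xi$. The first integrals are constant on the affinoid, which gives the claim.

(2) The reduction is a reduced connected affine variety, and its formation commutes with extension of $C$. Some $\eta\in Y_{\xi,m}(C)$ reduces to a smooth point. So the statement ``$\eta$ reduces to a smooth point of the reduction of $Y_{\eta,m}$'' holds for one point of $E$, and hence for all. Every closed point of the reduction lifts to $Y_{\xi,m}(C)$. Thus the reduction is smooth, and therefore irreducible.

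(3) The maps $Y_{\xi,m+1}\to Y_{\ph\xi,m}$ are finite \'etale. Their degrees are nondecreasing and at most $q^n$, so they are eventually constant.
\end{proof}

\subsection{Dense frames}

\begin{definition}
A frame is \emph{dense} if $d=q^n$. Equivalently, two points with the same image under some $\ph^m$ lie on the same leaf.
\end{definition}

\begin{construction}\label{con:split}
Let $E$ be a frame. A finite extension of $E$ is \emph{split} if the associated cover of $D_\xi$ is trivial over $Y_\xi$. Composita and conjugates of split extensions are split. Let $E^{\rm s}$ be the completion of the union of the split extensions in $\overline E$.

Once $\xi$ is extended to $E^{\rm s}$, each $a\in E^{\rm s}$ becomes an analytic function on $Y_\xi$ of constant absolute value $|a|$. Cauchy's inequality on $Y_{\xi,0}$ gives $|\partial_ja|\le|a|/\varepsilon$ on split extensions. So the $\partial_j$ extend to $E^{\rm s}$. Any extension of $\ph$ to $\overline E$ maps $E^{\rm s}$ into itself, because $\ph$ maps leaves to leaves.
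\end{construction}

\begin{proposition}\label{prop:dense}
Let $E$ be a frame. There is a dense frame $E'$ with $E\subset E'\subset\widetilde E$, whose Frobenius and derivations extend those of $E$, with the following properties.
\begin{enumerate}
\item The field $E'$ is the completion of a union of split extensions. Restriction identifies the leaves of $E'$ with those of $E$.
\item Let $x,y$ be perfect points with $y_m\in Y_{x_m}$ for all $m$. Then $y|_{E'}$ is the point above $y_0$ on the leaf through $x|_{E'}$.
\item The excess of $E'$ is at most that of $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:quot} to the fibres of $\ph^m\colon Y_\xi\to Y_{\ph^m\xi}$. We obtain subfields $E_m\subset E$ of index $d^m$, with
\[
E_0=E,\qquad \ph^mE\subset E_m,\qquad \ph E_m\subset E_{m+1}\subset E_m .
\]
The fields $E^{(m)}=\ph^{-m}E_m\subset\widetilde E$ form an increasing chain of finite extensions of $E$. Let $E'$ be the closure of their union.

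An element of $E_m$ is constant on the fibres of $\ph^m\colon Y_{x_m}\to Y_{x_0}$, so it descends to an analytic function on $Y_{x_0}$. This defines a section over $Y_{x_0}$ of the cover attached to $E^{(m)}$, passing through $x|_{E^{(m)}}$. Since $x$ is arbitrary, $E^{(m)}$ is split. If $y_m\in Y_{x_m}$, the value of the section at $y_0$ is $y|_{E^{(m)}}$.

We have $\ph E^{(m+1)}\subset E^{(m)}$, with index $d$. Hence $\ph E'\subset E'$, and the residue field $K'$ of $E'$ satisfies $[K':K'^q]\le d$. With the derivations of Construction \ref{con:split}, $E'$ is a frame.

The sections just defined give a family of points of $E'$ parametrized by $Y_{x_0}$. Over the polydisc $|z|\le|q|\varepsilon$ these points are near one another, by Cauchy's inequality. Points with near images under $\ph$ are near, so the same holds over each $Y_{x_0,m}$. By Lemma \ref{lem:leaves}(1), the family lies in a leaf of $E'$, and restriction maps this leaf back to $Y_{x_0}$. The two maps are mutually inverse near the base points, hence everywhere. This proves (1) and (2). It also shows that $\ph$ has degree $d$ on the leaves of $E'$. So $[K':K'^q]=d$, and $E'$ is dense.

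Lift a basis of $K'$ over $K'^q$ to some $E^{(m)}$. For all large $m$, these lifts form an integral basis both of $E^{(m)}$ over $\ph E^{(m+1)}$ and of $E'$ over $\ph E'$. Thus $e(E'/\ph E')=e(E_m/E_{m+1})$ for all large $m$. On the other hand,
\[
\sum_{j<m}e(E_j/E_{j+1})=e(E/E_m)\le e(E/\ph^mE)=m\,e(E/\ph E).
\]
Dividing by $m$ and letting $m\to\infty$ proves (3).
\end{proof}

\begin{lemma}\label{lem:core}
Let $E$ be a dense frame and $a\in\cO_E$. If $\sup_{\eta\in Y_\xi}|a(\eta)-a(\xi)|<1$, then the residue $\bar a$ lies in the core.
\end{lemma}

\begin{proof}
By homogeneity, the supremum is independent of $\xi$. In $\widetilde E$, the Teichm\"uller lift of $\bar a^{1/q^j}$ is $\lim_m\ph^{-m-j}(a)^{q^m}$. Let $x,y$ be perfect points with $x_0=y_0$. Then $x_{m+j}$ and $y_{m+j}$ lie on the same leaf, so the limit has the same value at $x$ and $y$. By Ax--Sen--Tate it lies in $E$. Hence $\bar a\in K^{q^j}$ for all $j$.
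\end{proof}

\subsection{Cutting a frame along a closed form}

\begin{definition}
Let $E$ be a frame, and let $\beta\in\Lambda$ satisfy $0<|\beta|<1$. A closed form $w\in\cF^\vee$ is an \emph{eigenclass} with eigenvalue $\beta$ if, along $\cF$,
\[
\ph^*w=\beta w+d\gamma\qquad\text{for some }\gamma\in E .
\]
\end{definition}

The local primitive of $w$ vanishing at $\xi$ extends to an analytic function $W(\xi,\cdot)$ on $Y_\xi$, by means of the equation
\begin{equation}\label{eq:W}
W(\ph\xi,\ph\eta)=\beta\,W(\xi,\eta)+\gamma(\eta)-\gamma(\xi).
\end{equation}
We call $w$ \emph{bounded} if this function is bounded on $Y_\xi$. The bound is then independent of $\xi$.

\begin{lemma}\label{lem:bounded}
In a dense frame, a bounded eigenclass is of the form $dh$ with $h\in E$.
\end{lemma}

\begin{proof}
Put $h=\sum_{m\ge1}\beta^{m-1}\ph^{-m}(\gamma)\in\widetilde E$. Let $x,y$ be perfect points with $y_m\in Y_{x_m}$ for all $m$. Iterating \eqref{eq:W}, and using that $\beta^mW(x_m,y_m)\to0$, we get
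\[
W(x_0,y_0)=h(y)-h(x).
\]
By density this applies whenever $x_0=y_0$, so $h\in E$. By Lemma \ref{lem:leaves}(3), every pair of points on a leaf is of the form $(x_0,y_0)$. Hence $w=dh$.
\end{proof}

\begin{proposition}\label{prop:cut}
Let $E$ be a frame of dimension $r$ and excess $e$. Let $w$ be an unbounded eigenclass with eigenvalue $\beta$. There is a Cohen subfield $E_1\subset E$ of finite index, to which $\cF$ and $w$ descend. It carries a frame with Frobenius lift $\ph_1$, foliation $\ker w\subset\cF$, dimension $r-1$, and excess
\[
e+1-v(\beta).
\]
Write $\pr$ for restriction of points to $E_1$. There is an integer $m_0$ for which the following hold.
\begin{enumerate}
\item If $\pr\xi=\pr\eta$, then $\eta\in Y_{\xi,m_0}$ and $W(\xi,\eta)=0$. So for $m\ge m_0$ the image $\pr(Y_{\xi,m})$ is a smooth connected affinoid, to which $W$ descends.
\item The map $\ph_1$ sends $\pr(Y_\xi)$ into $\pr(Y_{\ph\xi})$, and $W(\ph_1\eta,\ph_1\eta')=\beta W(\eta,\eta')$ for $\eta,\eta'\in\pr(Y_\xi)$.
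\item For a perfect point $x$, the point $x_0^1$ of $E_1$ attached to $x$ and $\ph_1$ lies in $\pr(Y_{x_0,m_0})$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a direction in which $W$ is unbounded.} Let $Y^i_{\xi,m}\subset Y_{\xi,m}$ be the affinoids of the one-dimensional frame $(E,\ph,\partial_i)$. Suppose that $|W|\le b$ on the leaves of all these frames. Choose $m$ so that the supremum of $|W(\xi,\cdot)|$ on $Y_{\xi,m}$ exceeds $b$. Rescale $W(\xi,\cdot)$ and the $z_j$ to have norm $1$, and let $\overline W,\bar z_j$ be their reductions. These are functions on an irreducible variety, by Lemma \ref{lem:leaves}(2). The function $\overline W$ is nonzero and vanishes at the reduction of $\xi$.

For each $\eta\in Y_{\xi,m}(C)$, the curve $Y^i_{\eta,m}$ maps onto the $z_i$-disc. It therefore reduces to an infinite set, on which $\overline W$ and the $\bar z_j$ with $j\neq i$ are constant. So $\overline W$ is algebraic over the field generated by these $\bar z_j$. This holds for every $i$, and the $\bar z_j$ are algebraically independent. Hence $\overline W$ is constant, a contradiction. We fix $i$ such that $W$ is unbounded on the leaves of $\partial_i$.

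\emph{Step 2: the subfield.} Choose $R\in|\Lambda^\times|$ with $R\ge|\gamma|$. Choose $m_0$ so that the supremum of $|W(\xi,\cdot)|$ on $Y^i_{\xi,m_0}$ exceeds $R$. Let $U_\xi$ be the connected component of $\{|W(\xi,\cdot)|\le R\}\subset Y^i_{\xi,m_0}$ containing $\xi$.

The curve $Y^i_{\xi,m_0}$ has smooth irreducible reduction, on which the rescaled function $W$ is nonconstant. The residue class of $\xi$ is an open disc. Weierstrass preparation on this disc shows that
\[
W(\xi,\cdot)\colon U_\xi\to\{|W|\le R\}
\]
is finite and surjective. It is \'etale, because $w(\partial_i)$ is a nonzero element of $E$ and so has no zeros. We have $U_\eta=U_\xi$ for $\eta\in U_\xi$. By \eqref{eq:W}, we also have $\ph(U_\xi)\subset U_{\ph\xi}$.

The sets $S_\xi=\{\eta\in U_\xi: W(\xi,\eta)=0\}$ satisfy the hypotheses of Lemma \ref{lem:quot}. Put $E_1=E^S$. Then (1) holds. The affinoid $Y_{\xi,m_0}$ is a union of fibres of $\pr$. The functions $W$ and $z_j$, $j\ne i$, are constant on these fibres. Hence $\cF$, $w$ and the forms $dz_j$, $j\ne i$, descend to $E_1$. So does the dual basis of $\cF$, which contains $D=\partial_i/w(\partial_i)$.

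\emph{Step 3: the new Frobenius lift.} On $U_\xi$, an element $a\in E_1$ is a function of $W$. Its Taylor series defines a homomorphism
\[
\theta\colon E_1\to E_1\langle W/R\rangle,\qquad \theta(a)=\sum_{s\ge0}a_sW^s,\qquad a_s=D^s(a)/s! .
\]
For $a\ne0$ this series has no zeros, so $|a_s|R^s<|a|$ for $s\ge1$. Define
\[
\ph_1(a)=\sum_{s\ge0}\ph(a_s)(-\gamma)^s\in E .
\]
This is a continuous $\Lambda$-homomorphism, congruent to $\ph$ modulo $\pi$ on $\cO_{E_1}$. Its value at $\xi$ is $a(\zeta)$, for any $\zeta\in U_{\ph\xi}$ with $W(\ph\xi,\zeta)=-\gamma(\xi)$.

If $\eta\in S_\xi$, then $U_{\ph\eta}=U_{\ph\xi}$, and \eqref{eq:W} gives $W(\ph\eta,\zeta)=-\gamma(\eta)$. So the same $\zeta$ serves for $\eta$. Hence $\ph_1(a)\in E_1$, and $\ph_1$ is a Frobenius lift on $E_1$.

Now let $\eta$ be any point of $Y_\xi$, with corresponding point $\zeta'\in U_{\ph\eta}$. Then $\zeta'\in Y_{\ph\xi}$, and
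\[
W(\zeta,\zeta')=\gamma(\xi)+W(\ph\xi,\ph\eta)-\gamma(\eta)=\beta W(\xi,\eta).
\]
This proves (2). For $j\ne i$, the function $z_j$ is constant on $U_{\ph\eta}$, so $z_j(\zeta')=qz_j(\eta)$. Thus $\ph_1$ preserves $\cF$, and
\[
\ph_1^*w=\beta w,\qquad \ph_1^*dz_j=q\,dz_j\quad(j\ne i).
\]
The basis of $\ker w$ dual to these $dz_j$ makes $E_1$ a frame.

\emph{Step 4: the excess.} Let $\nu$ generate the top exterior power of the conormal space of $\cF$ over $E_1$. Write $\ph^*\nu=b\nu$ and $\ph_1^*\nu=b_1\nu$. The map $\theta$ is the flow of $D\in\cF$, so $\theta^*\nu=f(W)\nu$ with $f\in E_1\langle W/R\rangle$ and $f(0)=1$. The flow is invertible, so $f$ is a unit, and all its values have absolute value $1$. It follows that $|b_1|=|b|$.

Take $\mu=\nu\wedge dz_1\wedge\dots\wedge dz_r$ for $\ph$, and the same form with $dz_i$ replaced by $w$ for $\ph_1$. The two Jacobians are $bq^r$ and $b_1\beta q^{r-1}$. The formula for the excess follows from \eqref{eq:jac}.

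\emph{Step 5: proof of (3).} By Notation \ref{not:perfect}, $x_0^1=\lim_s\ph_1^s(\pr x_s)$. We have seen that $\ph_1$ maps $\pr(U_\xi)$ into $\pr(U_{\ph\xi})$. So every term of this sequence lies in the closed disc $\pr(U_{x_0})$, and so does the limit.
\end{proof}

\section{Unipotent isocrystals at the generic point}

We now apply the two operations of \S2 to a flat connection. Our goal is Theorem \ref{thm:local}.

\subsection{Preliminaries on monodromy}

Let $\fn=\prod_{s>0}\fn_s$ be a complete graded Lie algebra over $\Lambda$, with $s\in v(\Lambda^\times)$ and each $\fn_s$ finite-dimensional. Its \emph{slopes} are the degrees $s$, counted with multiplicity $\dim\fn_s$. Let $N$ be the corresponding pro-unipotent group. Let $\delta$ be the automorphism which acts on $\fn_s$ by the power of $\pi$ of valuation $s$.

\begin{notation}
We denote by $c(\fn)$ the largest integer $c\ge0$ such that $\fn$ has $c$ slopes whose sum is at most $c$.
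\end{notation}

A form $\omega\in\fn\otimes\Omega_E$ is \emph{flat} if $d\omega+\frac12[\omega,\omega]=0$. Its gauge transform by $g\in N(E)$ is $\omega^g=g^{-1}\omega g+g^{-1}dg$. Iterated integration on $D_\xi$ gives the solution $T(\xi,\cdot)$ of $T^{-1}dT=\omega$ with $T(\xi,\xi)=1$. It satisfies $T(\xi,\zeta)=T(\xi,\eta)T(\eta,\zeta)$, and a gauge transformation replaces it by $g(\xi)^{-1}T(\xi,\eta)g(\eta)$.

In each finite-dimensional quotient of $N$, the elements $T(\xi,\eta)$ with $|\eta-\xi|\le|\pi|$ form a bounded set. The pullbacks of $\omega$ along two embeddings of Cohen fields which are congruent modulo $\pi$ are gauge equivalent, by means of $T$.

\begin{definition}
An \emph{$N$-isocrystal} over $E$ is a flat form $\omega$ such that $\ph^*\omega$ is gauge equivalent to $\delta\omega$ for one, and hence for every, Frobenius lift $\ph$.
\end{definition}

Let $M$ be a field with commuting derivations and field of constants $M_0$. The \emph{monodromy} of a flat $\fn$-valued connection over $M$ is the Lie algebra $\fm\subset\fn\otimes M_0$ of its differential Galois group. Up to conjugacy, it is the smallest closed subalgebra in which a gauge transform of the connection takes values. We use the following standard facts.
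\begin{enumerate}
\item[(M1)] If the connection takes values in its monodromy $\fm$, the horizontal sections attached to a unipotent $\fm$-module are its constant invariant vectors.
\item[(M2)] The monodromy is unchanged by finite extensions of $M$, since the group is connected. It commutes with the completed extensions of constants used below, since horizontal sections do.
\item[(M3)] Suppose that we enlarge the field, or keep fewer derivations. Assume that in every representation the span of the new horizontal sections comes from a subconnection of the old connection. Then the new monodromy is an ideal in the old one, after extension of constants. Indeed, every closed subgroup of a unipotent algebraic group is the stabilizer of a vector.
\end{enumerate}

\begin{definition}
We say that $\fn$ is \emph{of loop type} if it is an open subalgebra of a complete filtered Lie algebra with associated graded $\fg[t]$, where $\fg$ is absolutely simple.
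\end{definition}

\begin{lemma}\label{lem:ideal}
Let $\fn$ be of loop type. After any extension of scalars, let $\fm\subset\fn$ be an open subalgebra. Then every nonzero closed ideal of $\fm$ is open, and $\fm$ is not nilpotent.
\end{lemma}

\begin{proof}
Let $xt^j$ be the leading term of a nonzero element of the ideal. Let $V_m\subset\fg$ be the span of the $m$-fold brackets of $x$ with elements of $\fg$. Since $\fg=[\fg,\fg]$, we have $V_m\subset V_{m+1}$ for $m\ge1$. The union is a nonzero ideal, so $V_m=\fg$ for some $m$. The leading terms of $\fm$ include $\fg t^a$ for all large $a$. Taking $m$-fold brackets, we see that the same holds for the ideal, which is therefore open. In particular the centre of $\fm$ is zero, since no open subalgebra is abelian.
\end{proof}

\subsection{Construction of the foliation}

Order a homogeneous basis of $\fn$ by increasing slope. Its tails span closed ideals
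\[
\fn=\fh_0\supset\fh_1\supset\cdots,\qquad \dim\fh_j/\fh_{j+1}=1,\qquad[\fn,\fh_j]\subset\fh_{j+1}.
\]
Put $H_j=\exp\fh_j$, and let $\beta_j$ be the scalar by which $\delta$ acts on $\fh_j/\fh_{j+1}$.

\begin{construction}\label{con:run}
Start with an $N$-isocrystal and a standard frame. At stage $j$ we have a frame $E$ and an $N$-isocrystal $\omega$ over $E$ such that $\omega|_\cF$ takes values in $\fh_j$. If the frame is not dense, we first enlarge it by Proposition \ref{prop:dense} and pull $\omega$ back.

Let $w$ be the image of $\omega|_\cF$ in $\fh_j/\fh_{j+1}$. It is a closed form. Write $\ph^*\omega=(\delta\omega)^g$. Modulo $H_j$, the element $g$ is constant along $\cF$. So $g=g_0g_1$, with $g_0$ constant along $\cF$ and $g_1\in H_j(E)$. Since $\fh_j/\fh_{j+1}$ is central in $\fn/\fh_{j+1}$, we find that $w$ is an eigenclass with eigenvalue $\beta_j$, where $\gamma$ is the image of $g_1$. On a leaf, $T$ takes values in $H_j$, and its image in $H_j/H_{j+1}$ is $W$.

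Suppose that $w$ is bounded. By Lemma \ref{lem:bounded}, a gauge transformation in $H_j(E)$ moves $\omega|_\cF$ into $\fh_{j+1}$. We pass to stage $j+1$ with the same frame.

Suppose that $w$ is unbounded, and let $E_1$ be given by Proposition \ref{prop:cut}. We call this step a \emph{cut}. On the fibres of $\pr$, the function $T$ takes values in $H_{j+1}$ and defines a descent cocycle for $E/E_1$. Torsors under pro-unipotent groups such as $H_{j+1}$ are trivial. So after a gauge transformation in $H_{j+1}(E)$, which does not change $w$, we have $T=1$ on these fibres. Then $\omega$ descends to $E_1$.

The maps $\ph,\ph_1\colon E_1\to E$ are congruent modulo $\pi$, so $\ph_1^*\omega=(\delta\omega)^{g'}$ for some $g'\in N(E)$. The identity
\[
T(\ph_1\pr\xi,\ph_1\pr\eta)=g'(\xi)^{-1}\,\delta T(\xi,\eta)\,g'(\eta)
\]
shows that $g'$ is constant on the fibres of $\pr$. Thus $\omega$ is an $N$-isocrystal over $E_1$. Its restriction to $\ker w$ takes values in $\fh_{j+1}$, and we pass to stage $j+1$ with the frame $E_1$.
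\end{construction}

\begin{proposition}\label{prop:run}
Construction \ref{con:run} makes at most $c(\fn)$ cuts. If the initial field has rank $n$, then after finitely many stages the frame no longer changes. The final frame is dense, has dimension at least $n-c(\fn)$, and satisfies $\omega|_\cF=0$ in a suitable gauge.
\end{proposition}

\begin{proof}
The excess starts at $0$ and is always nonnegative. Passing to a dense frame does not increase it, and a cut at stage $j$ adds $1-v(\beta_j)$. So after $c$ cuts, the $c$ slopes involved have sum at most $c$. This gives $c\le c(\fn)$. Between two cuts the frame changes at most once. The gauge transformations made after the last change have a convergent product.
\end{proof}

\subsection{Algebraicity}

\begin{theorem}\label{thm:local}
Let $K$ be the separable closure of a finitely generated extension of $\overline\bF_p$. Let $\fn$ be of loop type. Let $\omega$ be an $N$-isocrystal with open monodromy, over a Cohen field with residue field $K$. Then there is an algebraically closed subfield $k\subset\overline K$ with
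\[
\trdeg(k/\overline\bF_p)\le c(\fn)
\]
such that $\omega$ is gauge equivalent to $0$ over a Cohen field with residue field $Kk$.
\end{theorem}

The proof occupies the rest of this section. Let $n=\trdeg(K/\overline\bF_p)$. We carry out Construction \ref{con:run} twice.

The \emph{first run} starts from $\omega$. Let $E^*$ be its final frame, $K^*$ the residue field of $E^*$, and $k$ its core. The rank of $E^*$ is at least $n-c(\fn)$, by Proposition \ref{prop:run}. It is at most $\trdeg(K^*/k)=n-\trdeg(k/\overline\bF_p)$, since $k$ is perfect. So $\trdeg(k/\overline\bF_p)\le c(\fn)$.

The \emph{second run} starts from the pullback of $\omega$ to a Cohen field $E^\circ$ with residue field $Kk$. All its frames contain $\Lambda_k$, because near points agree on $\Lambda_k$. We first show that its foliations have no other first integrals. For this we compare the two runs inside $\widetilde E=\Lambda_{\overline K}$, which is common to all the frames. A star will indicate objects attached to $E^*$.

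\begin{construction}
For a perfect point $x$ and $j\ge0$, put
\[
\Gamma(x,j)=\varprojlim_m\,Y^*_{x^*_m,\,m+j},
\]
with transition maps $\ph$. This is a compact connected space, and it surjects onto $Y^*_{x_0^*,j}$. After enlarging $C$, each of its points is a perfect point $y$. Composition with $\ph^{-1}$ carries $\Gamma(x,j)$ to $\Gamma(x\circ\ph^{-1},j+1)$.
\end{construction}

\begin{lemma}\label{lem:track}
For every frame of the second run and every $\Gamma=\Gamma(x,j)$, the continuous map $y\mapsto y_0$ sends $\Gamma$ into $Y_{x_0,m}$ for some $m$.
\end{lemma}

\begin{proof}
Applied to the shifts of $\Gamma$, the statement gives $y_s\in Y_{x_s}$ for all $s$. We prove it by induction along the run, together with the following assertion.
\begin{enumerate}
\item[(B)] For $y\in\Gamma$, the sequence $T(x_s,y_s)$ is bounded in every finite-dimensional quotient of $N$.
\end{enumerate}
Consider two frames whose fields satisfy $E_1\subset E_2$, and whose $N$-isocrystals agree up to gauge. The point $x_s$ for $E_1$ is congruent modulo $\pi$ to the restriction of the point $x_s$ for $E_2$, and likewise for $y$. So if $x_s$ and $y_s$ are near for $E_2$, then (B) holds for $E_1$ if and only if it holds for $E_2$.

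For $E^*$ we have $T(x^*_s,y^*_s)=1$. Let $K_1$ be $Kk$ or a residue field of the first run. Then $K_1^{p^a}\subset K^*$ for some $a$, so $x_s$ and $y_s$ are near for the corresponding frame. Going back along the first run, and then up to $E^\circ$, we obtain (B) for $E^\circ$. The leaves of the standard frame on $E^\circ$ are the whole polydiscs. So the statement holds for $E^\circ$, by compactness of $\Gamma$ and Lemma \ref{lem:leaves}(1).

When we pass to a dense frame, the statement persists by Proposition \ref{prop:dense}(1) and (2). Hence so does (B).

Consider a cut from $E$ to $E_1$. Assertion (B) persists, since restrictions of near points are near. By Proposition \ref{prop:cut}(3), the map $y\mapsto y^1_0$ sends $\Gamma$ into $\pr(Y_{x_0,m})$ for some $m\ge m_0$. Similarly, $x_s^1$ and $y_s^1$ lie in $\pr(Y_{x_s})$. By Proposition \ref{prop:cut}(2),
\[
W(x^1_0,y^1_0)=\beta^s\,W(x^1_s,y^1_s).
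\]
The right side tends to $0$ by (B). So $\Gamma$ maps into the zero set of $W(x_0^1,\cdot)$ in $\pr(Y_{x_0,m})$. This zero set is a smooth affinoid tangent to $\ker w$. Since $\Gamma$ is connected, it maps into the component containing $x_0^1$. We conclude by Lemma \ref{lem:leaves}(1).
\end{proof}

\begin{lemma}\label{lem:const}
Let $E$ be a frame of the second run, and let $C_k$ be the completed algebraic closure of $\Lambda_k$. The field of constants of $\cF$ is $C_k$ in $E^{\rm s}$, and $\Lambda_k$ in $E$.
\end{lemma}

\begin{proof}
We first claim that if $a\in\cO_E$ satisfies $\sup_{\eta\in Y_\xi}|a(\eta)-a(\xi)|=\tau<1$, then $\bar a\in k$. Choose $s$ and $a^*\in\cO_{E^*}$ with residue $\bar a^{q^s}$. Any two points on a leaf of $E^*$ are of the form $x_0^*,y_0^*$ with $y\in\Gamma(x,j)$. By Lemma \ref{lem:track}, $|a(y_0)-a(x_0)|\le\tau$. Since $a^*\equiv a^{q^s}$ modulo $\pi$ in $\widetilde E$, we get
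\[
|a^*(y_0^*)-a^*(x_0^*)|\le\max(\tau,|\pi|).
\]
The claim follows from Lemma \ref{lem:core}. Applying it to Teichm\"uller lifts of elements of the core, we see that the core of $E$ is $k$.

Epp's theorem \cite{Ep} therefore applies. For each finite $M/E$, it gives a finite $\Lambda'/\Lambda_k$ such that $M\Lambda'$ and $\Lambda'$ have a common uniformizer. In such a field, lifts of a $k$-basis of the residue field form an orthonormal basis over $\Lambda'$.

Finite extensions of $\Lambda_k$ are split, so $C_k$ consists of constants of $E^{\rm s}$. Conversely, let $f\in E^{\rm s}$ be a constant. It lies in the closure of an increasing union of fields $M\Lambda'$ as above. Extending bases successively, we can write
\[
f=\sum_{i\ge0}c_ie_i,\qquad c_i\in C_k,\quad c_i\to0,\quad e_0=1,
\]
where the $e_i$ have norm $1$ and residues linearly independent over $k$.

Suppose that $f\notin C_k$. Dividing $f-c_0$ by its largest coefficient gives a constant $f'$ of norm $1$, whose residue is not in $k$. There are $s\ge0$ and $a\in\cO_E$ with $|f'^{\,p^s}-a|<1$. As $f'$ is constant on leaves, the claim gives $\bar a\in k$, a contradiction.

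Finally, an orthonormal basis of $E$ over $\Lambda_k$ remains orthonormal over $C_k$. So $E\cap C_k=\Lambda_k$.
\end{proof}

\begin{lemma}\label{lem:opencut}
In the second run, openness of the monodromy of $\omega|_\cF$ is preserved by a cut.
\end{lemma}

\begin{proof}
By (M2), $\omega|_\cF$ has open monodromy over $E_1$. By Lemma \ref{lem:const}, the foliations $\cF$ and $\ker w$ both have constants $\Lambda_k$. Choose a gauge in which $\omega|_{\ker w}$ takes values in its monodromy $\fm_1$. Let $D$ be the derivation from the proof of Proposition \ref{prop:cut}. It commutes with the derivations $\partial'_j$ of the new frame. Let $b$ be the image of $\omega(D)$ modulo $\fm_1$. Flatness gives
\[
\partial'_jb+[\omega(\partial'_j),b]=0\pmod{\fm_1}.
\]
By (M1), $b$ is constant and $\fm_1$-invariant. So $\fm_1+\Lambda_kb$ is a closed subalgebra containing the values of $\omega|_\cF$, and it is therefore open. Hence $\fm_1$ is open.
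\end{proof}

\begin{lemma}\label{lem:opendense}
In the second run, openness of the monodromy of $\omega|_\cF$ is preserved on passing to a dense frame.
\end{lemma}

\begin{proof}
It suffices to show that the monodromy over $E^{\rm s}$ is open. The span of the horizontal sections over $E^{\rm s}$ is Galois stable, so it descends to $E$ by Ax--Sen--Tate. By (M3) and Lemma \ref{lem:ideal}, the monodromy over $E^{\rm s}$ is open or zero.

Suppose that it is zero, and write $\omega|_\cF=h^{-1}dh$ with $h\in N(E^{\rm s})$. Put $\Pi=\Gal(\overline E/E\overline\Lambda_k)$. By Lemma \ref{lem:const}, for $\sigma\in\Pi$ we have
\[
\chi(\sigma):=\sigma(h)h^{-1}\in N(C_k).
\]
The map $\chi$ is a continuous anti-homomorphism. Let $\Delta$ be its image, a compact group.

Extend $\ph$ to an automorphism $\widetilde\ph$ of the completion of $\overline E$. Write $\ph^*\omega=(\delta\omega)^g$. Both $\widetilde\ph(h)$ and $\delta(h)g$ trivialize this form along $\cF$. So $\widetilde\ph(h)=b\,\delta(h)\,g$ with $b\in N(C_k)$, and
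\[
\widetilde\ph\big(\chi(\widetilde\ph^{-1}\sigma\widetilde\ph)\big)=b\,\delta(\chi(\sigma))\,b^{-1}.
\]
Since $[E:\ph E]$ is finite, $\widetilde\ph^{-1}\Pi\widetilde\ph$ is a subgroup of finite index in $\Pi$. Hence the automorphism $\Theta=\widetilde\ph^{-1}\circ\operatorname{Int}(b)\circ\delta$ of $N(C_k)$ maps $\Delta$ onto a subgroup of finite index.

The automorphism $\Theta$ preserves each $H_j$, and it multiplies absolute values on $H_j/H_{j+1}$ by $|\beta_j|<1$. Let $\Delta_j$ be the image of $\Delta\cap H_j$ in $H_j/H_{j+1}$. It is compact, so $\Theta\Delta_j\ne\Delta_j$ unless $\Delta_j=0$. For every $m$ we have
\[
\prod_{j<m}[\Delta_j:\Theta\Delta_j]\le[\Delta:\Theta\Delta].
\]
So $\Delta_j=0$ for all large $j$. Then $\Delta$ embeds in some $N/H_j$, and it is nilpotent. So is its Zariski closure $\overline\Delta$.

The coset $\overline\Delta h$ is $\Pi$-invariant. By Ax--Sen--Tate, it is defined over $E\widehat\otimes_{\Lambda_k}C_k$. Over that field $\omega|_\cF$ therefore reduces to $\overline\Delta$. By (M2) its monodromy over $E$ is nilpotent, contrary to Lemma \ref{lem:ideal}.
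\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
In the final frame of the second run, $\omega|_\cF$ is trivial. By Lemmas \ref{lem:opencut} and \ref{lem:opendense}, the monodromy of $\omega$ over $E^\circ$ is not open. By Lemma \ref{lem:ideal}, it remains to show that it is an ideal in the monodromy of the given $N$-isocrystal.

By (M2), we may replace $K$ by a finite extension inside $Kk$. We may then assume that $K$ has a $p$-basis $s_1,\dots,s_n$ such that $s_1,\dots,s_a$ is a transcendence basis of $k$. Let $E$ be a Cohen field with residue field $K$, and lift the $s_i$ to $E$. We can take for $E^\circ$ the completion of $E(s_1^{1/p^\infty},\dots,s_a^{1/p^\infty})$. Its derivations are spanned by the $\partial/\partial s_i$ with $i>a$. It has an orthonormal basis over $E$ consisting of fractional monomials in $s_1,\dots,s_a$, and these derivations kill that basis.

So in any representation, the horizontal sections over $E^\circ$ span the same space as the sections over $E$ which are horizontal for $\partial/\partial s_i$, $i>a$. By flatness, this space is stable under the whole connection. We conclude by (M3).
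\end{proof}

\section{Factorization of representations}

We return to $X_0$, $G$ and $\rho$ as in \S1.1. Since only $\Ad\rho$ matters, we take $G$ to be adjoint.

\subsection{Crystalline companions}

We recall the results that we need.

\begin{theorem}\label{thm:comp}
\begin{enumerate}
\item The sheaf $\Ad\rho$ is pure of weight $0$. Its Frobenius polynomials have coefficients in one number field, and their roots are units away from $p$ \cite{La,De2}.
\item For each isomorphism $\overline\bQ_\ell\cong\overline\bQ_p$ there is an irreducible convergent $F$-isocrystal $\cA$ on $X_0$, with coefficients in a finite extension of $\bQ_p$, having the same Frobenius polynomials. Companions on a smooth variety over a finite field are unique up to semisimplification, and they preserve irreducibility \cite{Ab,Ke2}.
\item The arithmetic and geometric monodromy groups of $\cA$ are both $G$, acting by the adjoint representation \cite{DA1,Dr}.
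\item The groups $H^i(X,\Ad\rho)$ and $H^i(X_0,\cA)$ are pure of weight $i$ \cite{De1,Ke1}. By the trace formula, Frobenius has the same characteristic polynomial on both.
\end{enumerate}
\end{theorem}

Here $H^i(X_0,\cA)$ is rigid cohomology. We write $\Phi$ for its Frobenius. By (3), $\cA$ is the adjoint object of an $F$-isocrystal $P$ with structure group $G$.

\begin{theorem}\label{thm:slopes}
Let $V$ be a smooth connected variety over a perfect field, and let $\mathcal M$ be an overconvergent $F$-isocrystal on $V$.
\begin{enumerate}
\item The Newton polygon of $\mathcal M$ is constant on a dense open set, and it rises under specialization, with fixed endpoints. Where it is constant, $\mathcal M$ has a slope filtration by convergent $F$-isocrystals \cite{Ka,Ke3}.
\item Restriction of $\mathcal M$ to the generic point does not change its space of horizontal sections \cite[\S3]{DvH}.
\item Over the separable closure of the function field, the monodromy group of the underlying isocrystal consists of those elements of the geometric monodromy group of $\mathcal M$ which preserve the slope filtration and act trivially on its graded pieces \cite[Theorem 1.1.1]{DA2}, \cite[\S3]{DvH}.
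\end{enumerate}
\end{theorem}

These statements hold with coefficients in a finite extension of $\bQ_p$. One applies them to the underlying $\bQ_p$-linear object and then extends scalars.

\begin{lemma}\label{lem:nonunit}
Some companion $\cA$ is not unit-root. Such a companion has at least two generic slopes.
\end{lemma}

\begin{proof}
Suppose that all companions are unit-root. The Frobenius eigenvalues of $\Ad\rho$ are then algebraic integers of bounded degree, all of whose conjugates have absolute value $1$. So they are roots of unity of bounded order. By Chebotarev's theorem, this contradicts Zariski density.

The determinant of $\cA$ is trivial. If $\cA$ has a single generic slope, that slope is $0$, and $\cA$ is unit-root by Theorem \ref{thm:slopes}(1).
\end{proof}

\subsection{Deformations along an eigenvector of Frobenius}

Let $u\in H^1(X_0,\cA)$ be nonzero, with
\[
\Phi u=\alpha u,\qquad \lambda=v(\alpha)>0,\qquad[u,u]=0 .
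\]
We enlarge the coefficient field $\Lambda$ and the base field, so that $G$ is split, $u$ is defined over $\Lambda$, and $\Lambda$ has residue field $\bF_q$. We also arrange that all generic slopes of $\cA$ lie in $v(\Lambda^\times)$. This does not change $\lambda$.

\begin{proposition}\label{prop:arc}
There are compatible deformations $P_j$ of the convergent $G$-isocrystal underlying $P$, over $\Lambda[t]/t^{j+1}$, such that $P_1$ has class $u$. They carry compatible isomorphisms
\[
F^*P_j\cong[\alpha]P_j ,
\]
where $[\alpha]$ denotes base change along $t\mapsto\alpha t$. The geometric monodromy group of $P_j$ is the whole algebraic group $G(\Lambda[t]/t^{j+1})$.
\end{proposition}

\begin{proof}
We regard $P$ as a torsor on the convergent site, with sheaf of infinitesimal automorphisms $\cA$. The class $u$ gives $P_1$, and the equation $\Phi u=\alpha u$ gives the required isomorphism.

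Suppose that $P_j$ has been constructed. The obstruction $o\in H^2(X_0,\cA)$ to extending it satisfies $\Phi o=\alpha^{j+1}o$. For $j=1$ it is $\frac12[u,u]=0$. For $j\ge2$ it vanishes, because $\alpha^{j+1}$ has weight greater than $2$. The extensions form a torsor under $H^1(X_0,\cA)$. Changing an extension $P'$ by a class $b$ changes the difference between $F^*P'$ and $[\alpha]P'$ by $(\Phi-\alpha^{j+1})b$. This operator is invertible, again by weights. So we can make the difference zero.

The monodromy group of $P_1$ is a subgroup of $G\ltimes\fg t$ which surjects onto $G$. Its intersection with $\fg t$ is $0$ or $\fg t$. In the first case it is conjugate to $G$, and then $u=0$. So it contains $\fg t$. Since $\fg=[\fg,\fg]$, taking commutators gives the result for all $j$.
\end{proof}

\begin{construction}\label{con:N}
The $P_j$ define an $F$-isocrystal with structure group $G(\Lambda[[t]])\rtimes\mathbb G_m$. The object attached to $\fg[[t]]$ is a complete filtered Lie algebra. Its $i$-th graded piece is $\cA$ with Frobenius multiplied by $\alpha^{-i}$.

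Let $K$ be the separable closure of the function field of $X$, and let $E$ be a Cohen field with residue field $K$. Over $E$, each graded piece of a slope filtration has the form $V\otimes_\Lambda E$, with trivial connection and with Frobenius a power of $\pi$ times $\ph$. The spaces $V$ give a graded fibre functor over $\Lambda$. Apply it to the Lie algebra above. Let $\fn$ be the part of negative slope, graded by minus the slope. Since $\lambda>0$, the algebra $\fn$ has finite-dimensional graded pieces and is of loop type.

The tensor splittings of the slope filtration over $E$ form a torsor under $N$. Choose one. The connection becomes a flat form $\omega\in\fn\otimes\Omega_E$, and the Frobenius structure becomes a gauge equivalence between $\ph^*\omega$ and $\delta\omega$. Thus $\omega$ is an $N$-isocrystal. By Proposition \ref{prop:arc} and Theorem \ref{thm:slopes}(3), its monodromy is all of $\fn$.
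\end{construction}

\begin{lemma}\label{lem:count}
We have $c(\fn)<(1+2/\lambda)\dim G$.
\end{lemma}

\begin{proof}
The slopes of $\fn$ form $\dim G$ arithmetic progressions of positive numbers, each with difference $\lambda$. Suppose that $c>0$ slopes have sum at most $c$, and that $m_i$ of them belong to the $i$-th progression. Then
\[
c>\frac\lambda2\sum_im_i(m_i-1)\ge\frac\lambda2\Big(\frac{c^2}{\dim G}-c\Big),
\]
which is the desired inequality.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{thm:crys}
Let $\cA$ be a companion of $\Ad\rho$ which is not unit-root. Suppose that $H^1(X_0,\cA)$ contains a nonzero eigenvector $u$ of $\Phi$, of slope $\lambda>0$, with $[u,u]=0$. Then $\rho$ factors through some dimension $a<(1+2/\lambda)\dim G$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:local} to Construction \ref{con:N}. We obtain an algebraically closed field $k\subset\overline K$, of transcendence degree $a<(1+2/\lambda)\dim G$ by Lemma \ref{lem:count}. Over $Kk$ the connection of $\cA$ is trivial. So $\cA$ comes from $k$ there, and by Dieudonn\'e--Manin it is a direct sum of isoclinic objects.

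The compositum of $k$ and the function field of $X$ is the function field of a closed subvariety of $X_k$, of dimension $\dim X-a$. Let $Z$ be a smooth projective alteration of this subvariety \cite{dJ}. Over the separable closure of $k(Z)$, the $F$-isocrystal $\cA$ is a sum of isoclinic objects. The projectors onto these summands are unique, so they descend to $k(Z)$. They extend to $Z$ by Theorem \ref{thm:slopes}(2). By Theorem \ref{thm:slopes}(1), each summand is isoclinic at every point. So the Newton polygon of $\cA$ is constant on $Z$, and it equals the generic Newton polygon on $X$.

Spread $Z$ out to a smooth projective family $X'\to B$ with connected fibres, over a smooth connected $\overline\bF_p$-variety of dimension $a$. We get a dominant, generically finite morphism $X'\to X$. The closed subset of $X'$ where the Newton polygon is not generic misses the generic fibre. After shrinking $B$, it is empty.

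Let $b\in B$ be a closed point. The fibre $X'_b$ is defined over a finite field. On it, $\cA$ has a slope filtration, which has at least two steps by Lemma \ref{lem:nonunit}. Since $X'_b$ is proper, the steps are overconvergent. By Theorem \ref{thm:comp}(2), the restriction of $\Ad\rho$ to $X'_b$ is reducible.

The image of $\pi_1(X'_b)$ is the kernel of the surjection $\pi_1(X')\to\pi_1(B)$ \cite[X, 1.4]{SGA}. The image of $\pi_1(X')$ in $\pi_1(X)$ is open, so its image in $G$ is Zariski dense. Therefore the Zariski closure of $\rho(\pi_1(X'_b))$ is a normal subgroup of the adjoint simple group $G$. It acts reducibly on $\fg$, so it is trivial. Hence $\Ad\rho|_{X'}$ descends to $B$.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that $\rho$ does not factor through any dimension $a<5\dim G$. Then for every $\alpha$, the multiplicity of $\alpha$ on $H^1(X,\Ad\rho)$ is at most the multiplicity of $\alpha^2$ on $H^2(X,\Ad\rho)$. Moreover,
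\[
\dim H^1(X,\Ad\rho)\le\dim H^2(X,\Ad\rho).
\]
\end{theorem}

\begin{proof}
Suppose that the first inequality fails for $\alpha$. The sheaf $\Ad\rho$ is self-dual and pure of weight $0$, so its $L$-function has totally real coefficients. By purity, so does the characteristic polynomial of Frobenius on each $H^i$. The inequality therefore also fails for the complex conjugate $q/\alpha$.

Choose $\cA$ as in Lemma \ref{lem:nonunit}. Exchanging $\alpha$ and $q/\alpha$ if necessary, we may assume that $v(\alpha)\ge1/2$. The bracket gives a $\Phi$-equivariant quadratic map between generalized eigenspaces
\[
H^1(X_0,\cA)_\alpha\to H^2(X_0,\cA)_{\alpha^2},\qquad u\mapsto[u,u].
\]
By Theorem \ref{thm:comp}(4), the source has larger dimension than the target. So over $\overline\bQ_p$ its zeros form a nonempty projective variety. This variety is stable under the unipotent operator $\alpha^{-1}\Phi$. By Borel's fixed point theorem, it contains an eigenline. Theorem \ref{thm:crys}, with $\lambda\ge1/2$, now shows that $\rho$ factors through a dimension less than $5\dim G$. This is a contradiction.

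The hypothesis on $\rho$ is geometric, so we may extend $\bF_q$. We choose the extension so that distinct eigenvalues on $H^1$ have distinct squares. Summing the first inequality over $\alpha$ then gives the second.
\end{proof}

\end{document}
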